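# Incremental SSSP for Sparse Digraphs via Asymmetric Recourse

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the incremental single-source shortest paths (SSSP) problem, a digraph with weights in $[1,W]$ receives $m$ edge insertions, and $(1+\epsilon)$-approximate distances from a source must be available after each of them.

Kyng, Meierhans and Probst Gutenberg [KMP22] achieved total update time $\tilde O(m^{3/2})$ deterministically and $\tilde O(m^{4/3})$ with randomization. Liu [Liu25] and Cui, Li, Miao and Wang [CLMW26] have since reached $m^{1+o(1)}$. Both rely on a min-ratio cycle data structure with overhead $2^{O(\log^{167/168}m\,\log\log m)}$.

We replace that data structure by a hierarchy with *asymmetric recourse*: a deletion may cause many insertions at the next level, but only few deletions. This gives a deterministic algorithm with total update time $m\,2^{O(\log^{2/3}m)}\log(W)/\epsilon$. Randomizing one component gives $m\,2^{O(\sqrt{\log m\log\log m})}\log(W)/\epsilon$ against an adaptive adversary.

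## 1 Introduction

Distances from one source can be computed in near-linear time in a static graph. A basic question in dynamic graph algorithms is how much more it costs to keep them up to date while the graph changes.

A graph is *incremental* if it only gains edges and *decremental* if it only loses them. We study incremental weighted digraphs with a source $s$. The goal is to store estimates with $d(s,v)\le\hat d(v)\le(1+\epsilon)d(s,v)$ for all $v$, and to report matching paths on request. The adversary is *adaptive*: it may choose each insertion after seeing all earlier answers.

### 1.1 Prior Work

We write $n$ for the number of vertices, $m$ for the final number of edges and $W$ for the largest weight.

**Lower Bounds.** Approximation appears to be necessary. Under the min-weight 4-clique hypothesis, maintaining even one exact distance takes total time $m^{2-o(1)}$ [SVXY25].

**Combinatorial Algorithms.** In this paragraph $\epsilon$ is constant and $W$ is polynomial. The ES-tree [ES81] with weight rounding takes $\tilde O(mn)$ time, which Probst Gutenberg, Vassilevska Williams and Wein [PVW20] improved to $\tilde O(n^2)$. For sparse graphs, Chechik and Zhang [CZ21] obtained $\tilde O(m^{5/3})$ deterministically and $\tilde O(m\sqrt n+m^{7/5})$ with randomization. These bounds were lowered to $\tilde O(m^{3/2})$ and $\tilde O(m^{4/3})$ in [KMP22]. Near-linear time is known offline, and when all new edges leave the source [GK25].

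**Almost-Linear Time.** The interior point method of [CKL+22] reduces flow problems to finding min-ratio cycles, and it extends to incremental graphs [BLS23, CKLMP24]. Liu [Liu25] used it to solve incremental SSSP in time $m^{1+o(1)}\log W$ for $\epsilon\ge\exp(-\log^{0.99}m)$. The best current bound is $m^{1+o(1)}\log(W)/\epsilon$ for all $\epsilon$, by Cui, Li, Miao and Wang [CLMW26]. Both algorithms are deterministic.

**The Subpolynomial Factor.** Both algorithms inherit a factor $2^{O(\log^{167/168}m\,\log\log m)}$ from the min-ratio cycle structure of [CKLMP24]. A simpler and faster structure was recently derived from dynamic distance oracles [KMPS26]. For comparison, the distance oracle of [KMP24] has overhead $2^{O(\log^{6/7}m\,\log\log m)}$.

The smallest factors we know of in this line of work are for the dual, cut-based method, which handles static and decremental flow [BCK+24]. They are $2^{O(\log^{5/6}m\,\log\log m)}$ deterministically and $2^{O(\log^{3/4}m\,\log\log m)}$ with randomization.

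### 1.2 Our Contribution

Our first algorithm uses static low-stretch trees as its only substantial black box.

**Theorem 1.** *For every $\epsilon\in(0,1]$, there is a deterministic algorithm for $(1+\epsilon)$-approximate SSSP in incremental weighted digraphs with total update time*
$$m\cdot 2^{O(\log^{2/3}m)}\cdot\log(W)/\epsilon .$$
*It returns an estimate in $O(1)$ time and an approximate shortest path $\pi$ in $O(|\pi|)$ time.*

Randomization lowers the exponent further.

**Theorem 2.** *For every $\epsilon\in(0,1]$, there is a randomized algorithm for the same problem, with the same query times and total update time*
$$m\cdot 2^{O(\sqrt{\log m\log\log m})}\cdot\log(W)/\epsilon .$$
*Against an adaptive adversary, the time bound holds and all answers are correct with probability $1-O(1/m)$.*

The improvement over [KMP22] is polynomial. The improvement over [Liu25, CLMW26] is in the subpolynomial factor. We do not reach $\tilde O(m)$, which remains open.

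**Relation to Earlier Techniques.** Our contribution is the data structure: its asymmetric recourse, and its ability to answer a failed rebuild with a large flow step. It uses the following known ingredients.

- Pivots and balls come from [TZ05, ASZ20].
- Covering local paths by few low-stretch forests comes from [KMP24].
- Routing edges to portals appears in [CKLMP24].
- Our star recursion is modelled on the short cycle decomposition of [LSY19].
- Expander pruning was used for adaptive spanners in [BBP+22].

We claim no novelty for the reduction from SSSP to min-ratio cycles. Helper edges are due to [Liu25]. Certifying all targets by ball growing and recovering paths by local Dijkstra runs are due to [CLMW26]. We prove the variants that we need.

## 2 Preliminaries

The digraph $G$ starts without edges, and its weights $\omega(e)$ are integers in $[1,W]$ with $W\ge2$. We assume that $m\ge n$ is large and known, restarting whenever it doubles. We also assume $1/\epsilon\le m$ and $\log W\le m$, since otherwise running Dijkstra after each insertion is fast enough. Arithmetic operations have unit cost, and $\tilde O$ hides powers of $\log m$.

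**Graphs with Gradients.** Our data structures work on undirected multigraphs $H$. Each edge has a reference orientation, a *length* $w_e>0$ and a *gradient* $g_e$. The values $w_e$, $1/w_e$ and $|g_e|$ are at most $m^{O(1)}$.

A walk $P$ has length $w(P)$. Its signed edge-count vector is $\mathbf 1_P$, and $g(P)=g^\top\mathbf 1_P$. Let $\rho(H)$ be the least $\rho\ge0$ such that $|g(C)|\le\rho\,w(C)$ for all closed walks $C$. It suffices to check simple cycles.

We fix a tolerance $q\in[1/m,1]$ later. A closed walk $C$ is *violating* if $|g(C)|>q\,w(C)$.

**Definition 2.1.** A *step of gain $a$* is a circulation $z$ with $g^\top z\le-a$ and $w_e|z_e|\le1$ for all $e$.

**Observation 2.2.** *If $j$ violating walks together traverse each edge at most $c$ times, they yield a step of gain $qj/c$.*

*Proof.* Orient each walk $C$ so that $g(C)<0$, and add up the vectors $\mathbf 1_C/(c\,w(C))$. Use $w_e\le w(C)$ for $e\in C$. ∎

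**Forests.** For a spanning forest $T$, let $T[u,v]$ be the forest path from $u$ to $v$. For $e=(u,v)$ put $w_T(e)=w_e+w(T[u,v])$, and extend $w_T$ additively to walks.

**Theorem 2.3** ([AN19]; for this weighted form see [CKL+22]). *There is $\alpha=\tilde O(1)$ such that, given numbers $a_e\ge0$, one can deterministically find in $\tilde O(|E(H)|)$ time a spanning forest $T$ with $\sum_e a_ew_T(e)/w_e\le\frac\alpha2\sum_ea_e$.*

**Lemma 2.4.** *In a forest $T$ one can find, in near-linear time, a family of paths called* pieces *with the following properties.*

1. *Each piece is a single edge or the concatenation of two pieces, its* halves. *Each edge lies in $O(\log m)$ pieces.*
2. *Each vertex* owns *$O(\log^2m)$ pieces, and $T[u,v]$ is a concatenation of pieces owned by $u$ or $v$.*

*Proof.* Root the trees and partition the edges into heavy paths [ST83], each including the light edge above it. Build a balanced binary tree over the edges of each heavy path. Its nodes are the pieces.

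The root path of $v$ shares edges with $O(\log m)$ heavy paths, always in a top prefix. Mark both ends of each such prefix. On each of these heavy paths, $v$ owns the whole path and both halves of every piece that contains a mark.

The path $T[u,v]$ is the symmetric difference of two root paths, so it meets each heavy path in an interval with marked ends. A maximal piece inside this interval is either the whole heavy path, or has a parent that contains an end of the interval. ∎

**Expanders.** These are needed only in Section 5. A $\phi$-expander is a connected graph with conductance at least $\phi$.

**Theorem 2.5** ([SW19]).

1. *Given a multigraph with edge set $E$, $|E|\le m^{O(1)}$, and $\gamma\in(0,1)$, one can remove at most $\gamma|E|$ edges so that every component is a $\phi$-expander, where $1/\phi=(\log(m)/\gamma)^{O(1)}$. This takes time $|E|(\log(m)/\gamma)^{O(1)}$ and fails with probability at most $m^{-10}$.*
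2. *Let a simple $\phi$-expander with edge set $E$ undergo $j\le\phi|E|/10$ online deletions. In total time $O(j\log(m)/\phi^2)$, one can deterministically maintain a growing set of* pruned *vertices of volume at most $8j/\phi$ whose complement induces a $\phi/6$-expander.*

Part 1 extends from simple graphs to multigraphs by subdividing edges. To get failure probability $m^{-10}$ on small instances, repeat $O(\log m)$ times and test the spectral gaps by the power method. By Cheeger's inequality, this at worst squares $\phi$, up to a constant factor.

## 3 Algorithms Overview

**From Distances to Cycles.** We keep a positive flow from $s$ to all other vertices and lower its cost plus a barrier term. The derivatives of this objective define a graph $H_0$ with lengths and gradients. Once $\rho(H_0)\le1/2$, distances can be read off the flow. Until then we push flow around cycles. An edge whose flow has drifted is deleted from $H_0$ and inserted again with new values, so $H_0$ is fully dynamic.

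**A Hierarchy of Sparsifiers.** To find cycles, we maintain graphs $H_0,H_1,\dots,H_\ell$, each $\sqrt h$ times smaller than the one before, for a parameter $h$. Any loss that compounds across levels must be far below $h$. Earlier hierarchies [CKL+22, KMP24] impose this on the total number of updates passed down. To achieve it they run, inside each level, a dynamic spanner with a hierarchy of its own. This nesting is a main source of their overhead.

**Asymmetric Recourse.** We count insertions and deletions separately and only ensure
$$\mathrm{del}_{i+1}\le\lambda\,\mathrm{del}_i,\qquad \mathrm{ins}_{i+1}\le\lambda\,\mathrm{ins}_i+h^{O(1)}\mathrm{del}_i,\qquad\lambda=\tilde O(1).$$
The system is triangular, so the large factor $h^{O(1)}$ is paid once, not once per level. We therefore never repair a spanner. When a deletion destroys the replacement path of an edge, we insert that edge into the next level.

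**Large Steps.** Each rebuild tests many cycles of low congestion. If few are violating, we pass them to the next level. If many are, they combine into a step whose gain pays for the failed rebuild.

**Randomization.** The dominant compounding loss is now the stretch $\sigma$ of a static spanner, and the total overhead is
$$h^{O(1)}(\sigma\log m)^{O(\log_hm)}.$$
An elementary construction has $\sigma=3^{\lceil\log_hm\rceil}$, which gives Theorem 1. Sampled expanders have $\sigma=\tilde O(1)$. They provide no explicit replacement paths whose gradients we could test, so we first make all gradients small by a diffusion. This gives Theorem 2.

## 4 A Deterministic Algorithm

Let $h=\lceil2^{\log^{2/3}m}\rceil$, $K=h^3$ and $t=\lceil\log_hm\rceil$, so that $3^t=h^{o(1)}$. Outside the spanner construction we use only $\log m=h^{o(1)}$ and $h=m^{o(1)}$. An *amortized* bound $b$ per deletion means that the first $j$ deletions cost at most $jb$, for every $j$.

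### 4.1 Algorithm Description

We describe four layers from the inside out: spanners, sparsifiers, the flow, and the distance estimates.

**Definition 4.1.** A *robust spanner of stretch $\sigma$* receives a loopless graph $J$ with unit lengths, gradients, at most $N\le m$ vertices and maximum degree at most $K$. In time $NK^{O(1)}$ it returns either a step of gain $qN/K^{O(1)}$, or a set $S$ of at most $Nh^{9/4}$ edges.

In the second case it processes edge deletions in amortized time $K^{O(1)}$. Edges may join $S$, and they leave it only when deleted. At all times, every remaining edge $e=(u,v)$ has a $u$-$v$ walk $\pi$ in $S$ with at most $\sigma$ edges and $|g_e-g(\pi)|\le2\sigma q$.

#### The Spanner

The procedure $\mathrm{Embed}(J,j)$ takes a multigraph with at most $h^j$ vertices and maximum degree at most $h^3$. It selects an edge set $S$ and gives each edge $e$ a walk $\pi_e$ in $S$ between its ends. The *load* of a vertex is the number of visits to it by the walks assigned so far.

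Loops receive the one-vertex walk, which settles the case $j=0$. Otherwise, distribute the other edges greedily into $2h$ groups, each of maximum degree at most $h^2$. This is possible because each endpoint of an edge blocks fewer than $h$ groups. Process the groups in turn:

1. Call a vertex *busy* if its load is at least $3^jh^4$ when the group starts.
2. Scan the non-busy vertices once. If the current vertex has $h$ distinct non-busy neighbours in $J$ that are not yet leaves for this group, form a star with this vertex as center and these $h$ leaves. Add the star's edges to $S$.
3. The group edges whose ends are both leaves define a multigraph $J'$ on the stars. Call $\mathrm{Embed}(J',j-1)$ and add the edges it selects to $S$. Lift its walks by replacing each visit to a star with a walk leaf–center–leaf.
4. For the other group edges, add one representative per pair of endpoints to $S$. It serves as the walk for all these edges with the same endpoints.

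The robust spanner runs $\mathrm{Embed}(J,t)$ and tests the closed walks $e\,\pi_e^{-1}$. If at least $N$ are violating, it returns the step from Observation 2.2. Otherwise it adds each $e$ with a violating walk to $S$. When an edge is deleted, every remaining $e$ whose walk $\pi_e$ uses it joins $S$.

#### The Sparsifier

The sparsifier is built on a loopless graph $H$ with at most $M$ edges, where $M\ge K$. Isolated vertices are ignored. It either returns a step or maintains a graph $H'$ whose edges are paths in $H$, with the length and gradient of those paths.

Edges present at build time are *original*. A walk *survives* as long as none of its edges has been deleted. We maintain a growing set of *active* vertices. To *keep* an edge means to add it to $H'$ and activate its ends.

*Balls.* From each vertex $x$, run Dijkstra until it has settled $K$ vertices, a vertex of degree above $K$, or the whole component. Let $\mathrm{list}(x)$ be the settled vertices in order, starting with $x$. Let $\pi(x,y)$ be the computed paths. Activate

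- all vertices of degree above $K$,
- all vertices that occur in more than $K^2$ lists, and
- a greedy hitting set for the lists of size $K$.

At any time, the *pivot* $p(x)$ is the first active vertex of $\mathrm{list}(x)$, and the *ball* $B(x)$ consists of the vertices before it. If the list has no active vertex, then it is the whole component, and we let $B(x)$ be the whole list. Balls only shrink.

For an edge $e=(u,v)$ with $u,v\in B(x)$, let $C_{x,e}=\pi(x,u)\,e\,\pi(x,v)^{-1}$. Call $x$ *bad* if some $C_{x,e}$ is violating. If at least $M/K$ vertices are bad, take one violating walk for each and return the resulting step. Otherwise activate all bad vertices.

*Forests.* A *link* is a walk of original edges
$$\pi(x,a)^{-1}\,\pi(x,u)\,e\,\pi(x',b),$$
where $a\in\mathrm{list}(x)$, $u\in B(x)\cup\{x\}$, the edge $e$ joins $u$ to $x'$, and $b\in\mathrm{list}(x')$. A forest $T$ *covers* a link $P$ if $w_T(P)\le\alpha w(P)$.

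While uncovered links remain, compute another forest by Theorem 2.3. Each traversal of $e$ by an uncovered link $P$ contributes $w_e/w(P)$ to $a_e$.

*Detours.* Do the following for each forest $T$. Scan $T$ bottom-up. Whenever the remaining subtree at a vertex has total $H$-degree above $K$, make that vertex a *portal* and cut the subtree off. There are at most $2M/K$ portals, and each component of $T$ without its portals has total degree at most $K$.

For an edge $e=(u,v)\notin T$, let $a$ and $b$ be the first and last portals on $T[u,v]$. If there is none, let $a=b=u$. The *detour* of $e$ is
$$D_e=T[a,u]\;e\;T[v,b].$$
Note that $w(D_e)\le w_T(e)$. If at least $M/K$ closed detours are violating, return the resulting step. Otherwise keep every $e$ whose detour is closed and violating.

For each power of two $r$, form a *core graph*. It has one unit-length edge $(a,b)$ with gradient $g(D_e)/r$ for each non-closed detour with $w_T(e)\in(r/2,r]$. Split its vertices into copies of degree at most $K$, and run a robust spanner with $N=\lceil4M/K\rceil$. If the spanner returns a step $z$, return $\sum_ez_e\mathbf 1_{D_e}/(rK)$. Otherwise keep $e$ whenever its core edge is in $S$, now or later.

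*The graph $H'$.* Apply Lemma 2.4 to each forest. The edges of $H'$ are the surviving kept edges and the surviving pieces owned by active vertices. A one-edge piece is identified with that edge.

*Updates.* An edge inserted into $H$ is kept. When an edge $e'$ is deleted from $H$:

1. Remove $e'$ from $H'$, destroy the pieces that contain it, and activate its ends.
2. For each detour $D_e$ that contains $e'$, keep $e$ if it survives, and delete the core edge of $D_e$, if any, from its spanner.

Let $\lambda=\tilde O(1)$ and $\Gamma=K^{O(1)}$ be the bounds of Lemma 4.3 below, with $\lambda\ge2$ and $\Gamma\ge K$. They do not depend on $q$.

#### The Flow

We run one instance for each power of two $\tau\in[1,nW]$. It is responsible for distances in $[\tau,2\tau)$. It ignores loops, edges into $s$, and edges of weight at least $2\tau$. Set
$$R=\ln(2m+1),\qquad A=\lceil3(R+R^2)\rceil,\qquad k=\lceil\log_22m\rceil+1,$$
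$$A'=(12k+6)A+1,\qquad\mu=\epsilon\tau/A',\qquad Y=\lceil2\tau/\mu\rceil+A'=\tilde O(1/\epsilon).$$
An edge $e$ of $G$ has *cost* $c_e=\omega(e)/\mu+1/n$. Let $\delta(v)$ be the minimum of $Y$ and the cost of a cheapest $s$-$v$ path in $G$.

The graph $G^+$ is $G$ together with a *helper edge* $e_v=(s,v)$ of cost $y(v)$ for each $v\ne s$. Initially $y(v)=Y$.

We maintain a positive flow $f$ on $G^+$, initially $2$ on every helper edge. A new edge $(u,v)$ receives flow $1$, and $f_{e_u}$ grows by $1$ if $u\ne s$. All other changes to $f$ are circulations. Hence
$$\text{the net inflow at each }v\ne s\text{ equals }1+\mathrm{indeg}_{G^+}(v).\tag{1}$$
The objective is
$$\Phi=\sum_{e\in G^+}\Big(c_ef_e-\ln f_e+\frac1{f_e}\Big).$$
Each edge stores a snapshot $\bar f_e$ of its flow. The graph $H_0$ is $G^+$ with
$$w_e=1/\bar f_e+1/\bar f_e^{\,2},\qquad g_e=c_e-w_e .$$

*Levels.* Let $M_i=2m/h^{i/2}$, and let $\ell=O(\log_hm)$ be the first index with $M_\ell\le K$. Set
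$$\beta=15\sigma\alpha,\qquad q=\frac1{2(\ell+1)K\beta^\ell},\qquad\Lambda=\lambda^{\ell+1},\qquad\theta=\frac q{20\Lambda\Gamma}.$$
For $i<\ell$, sparsifier $i$ is built on $H_i$ with size bound $M_i$ and maintains $H_{i+1}$. It *expires* when its number of insertions into $H_{i+1}$ since the build would exceed $M_{i+1}/2$. We then destroy it together with all deeper sparsifiers.

*Pending flow.* A *node* is an edge of $H_0$, or a surviving piece with at least two edges in an existing sparsifier. Every edge of every $H_i$ is a node, and every node $\nu$ represents a walk in $H_0$. Each node stores a number $\mathrm{pend}(\nu)$, initially zero, and the flow is represented as
$$f=\bar f+\sum_\nu\mathrm{pend}(\nu)\mathbf 1_\nu .$$
Two operations change this representation without changing $f$.

- To *flush* a piece, move its pending amount to both of its halves, respecting orientations. Pieces are flushed when they are destroyed, each before its halves.
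- To *refresh* an edge $e$ of $H_0$, delete it, which destroys all pieces whose walks use it. Then move $\mathrm{pend}(e)$ into $\bar f_e$, so that $\bar f_e=f_e$, and insert $e$ as a new edge.

Changes to the cost of a helper edge, and the unit increases of its flow, are made during a refresh.

The procedure $\mathrm{Settle}$ repeats the following until it returns.

1. While some node has $w(\nu)|\mathrm{pend}(\nu)|>\theta$, flush it if it is a piece and refresh it otherwise.
2. Let $H_i$ be the deepest existing graph. If $i<\ell$, try to build sparsifier $i$. If $i=\ell$, look for a violating cycle by Bellman–Ford with arc lengths $qw_e\pm g_e$. Return if there is none, and otherwise turn it into a step by Observation 2.2.
3. If a step $z$ on $H_i$ was found, add $\theta z_\nu$ to $\mathrm{pend}(\nu)$ for every edge $\nu$ of $H_i$.

#### The Estimates

After an insertion into $G$, update $H_0$ and call $\mathrm{Settle}$. While some helper edge has $w_{e_v}\ge4A$, decrease $y(v)$ by $A$ and call $\mathrm{Settle}$ again.

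Then update the *labels* $\hat d_\tau$, which start at $0$ for $s$ and at $Y$ elsewhere. For $1\le j\le k$, maintain
$$V_j=\{v\ne s:\hat d_\tau(v)\ge y(v)+12Aj\},\qquad\mathrm{vol}(V_j)=\sum_{v\in V_j}(1+\mathrm{indeg}_G(v)).$$
While $V_k\neq\emptyset$, choose $j<k$ with $\mathrm{vol}(V_j)\le2\,\mathrm{vol}(V_{j+1})$. Such a $j$ exists because $\mathrm{vol}(V_1)\le2m$. Perform a *repair*: relax all edges of $G$ that enter $V_j$, then run Dijkstra inside $V_j$ from the current labels, using the costs $c$. Each vertex stores the edge that last lowered its label.

The output $\hat d(v)$ is the minimum of $\mu\,\hat d_\tau(v)$ over the instances with $\hat d_\tau(v)<Y$, or $\infty$ if there is none. We store it together with the instance that attains it.

### 4.2 Runtime

**Lemma 4.2.** *On a graph with $n'$ vertices, $\mathrm{Embed}(J,j)$ takes time $\tilde O(3^jn'h^4)$ and selects at most $6(2^j-1)n'h^2$ edges. Each walk makes at most $3^j$ vertex visits, and each load is at most $(2j+1)3^jh^4$. Consequently, our spanner satisfies Definition 4.1 with $\sigma=3^t$.*

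*Proof.* We use induction on $j$. The case $j=0$ is immediate. Leaves are disjoint, so $J'$ has at most $n'/h$ vertices. Its degrees are at most $h\cdot h^2$, so the recursive call is valid. Lifting triples the number of visits.

*Size.* The total load is at most $3^jn'h^3/2$, so at most $n'/(2h)$ vertices ever become busy. They are incident to at most $n'h^2/2$ edges.

In each group there are at most $n'$ star edges, and at most $n'h$ group edges touch a center. Any other edge in item 4 joins a non-busy non-center to a non-busy non-leaf. A non-busy non-center has fewer than $h$ such neighbours, so these edges need at most $n'h$ representatives.

Outside the recursion we therefore select at most $n'h^2/2+2h(n'+2n'h)\le6n'h^2$ edges. The recursive calls add at most $2h\cdot6(2^{j-1}-1)(n'/h)h^2$. The sum is the claimed bound.

*Load.* Consider the last group in which $v$ is not busy. Its load starts below $3^jh^4$. It is a leaf of at most one star and the center of at most one, so lifted walks add at most $3(2j-1)3^{j-1}h^4$. Later lifted walks avoid $v$. Item 4 adds at most $h^3$ over all groups. The sum is at most $(2j+1)3^jh^4$.

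*Time.* There are $2h$ calls on at most $n'/h$ vertices each, and $\tilde O(3^jn'h^4)$ further work. The resulting sum is geometric.

*The spanner.* Since $3^t=h^{o(1)}$, the set $S$ has at most $Nh^{9/4}$ edges, and the tested walks use each edge $K^{O(1)}$ times. This gives the required gain and deletion time. For a remaining edge $e\notin S$, the walk $\pi_e$ survives and $e\,\pi_e^{-1}$ is not violating. Hence $|g_e-g(\pi_e)|\le3^tq$. ∎

**Lemma 4.3.** *There are $\lambda=\tilde O(1)$ and $\Gamma=K^{O(1)}$ such that the sparsifier has the following properties.*

1. *A build takes time at most $\Gamma M$. It returns a step of gain $qM/\Gamma$, or a graph $H'$ with at most $M/(2\sqrt h)$ edges.*
2. *Each edge of $H$ lies in at most $\lambda$ pieces and kept edges in total.*
3. *An insertion takes time at most $\Gamma$. It causes at most $\lambda$ insertions and no deletions in $H'$.*
4. *A deletion causes at most $\lambda$ deletions in $H'$. Amortized, it takes time at most $\Gamma$ and causes at most $\Gamma$ insertions.*

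*Proof.* There are $O(MK^4)$ links, each with $O(K)$ edges. For our choice of $a_e$, Theorem 2.3 says that $w_T(P)/w(P)$ averages at most $\alpha/2$ over the uncovered links. So each forest covers at least half of them, and there are $O(\log m)$ forests. Each has $O(\log m)$ nonempty core graphs. This gives the build time and property 2.

In each forest, an edge lies on at most $K$ detours, and at most once on each. Indeed, a non-forest edge lies only on its own detour. A forest edge touches at most one component of $T$ without its portals. If it lies on $D_e$, then $e$ has an end in that component.

A step is returned in one of three places.

- A walk $C_{x,e}$ stays in $B(x)$ and uses each edge at most three times. An inactive vertex lies in at most $K^2$ balls. So the bad vertices give gain $qM/(3K^3)$.
- Closed detours give gain $qM/K^2$.
- A spanner step maps to a circulation in $H$, since merging the copies of a portal preserves flow conservation. Every edge used has length at most $r$ and lies on at most $K$ detours. So the image is a step, with $1/K$ times the gain.

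If no step is returned, the ball construction activates $\tilde O(M/K)$ vertices, and we keep $\tilde O(h^{9/4}M/K)=\tilde O(M/h^{3/4})$ edges. Each activation adds $\tilde O(1)$ pieces to $H'$. This proves properties 1 and 3.

A deletion removes at most $\lambda$ edges of $H'$ by property 2. It affects $\tilde O(K)$ detours. Each of these causes at most one spanner deletion, which costs amortized $K^{O(1)}$ time and additions to $S$. This proves property 4. ∎

By property 1 and the expiry rule, $H_i$ always has at most $M_i$ edges. Every step found on $H_i$ has gain at least $qM_i/\Gamma$. This includes $i=\ell$, because $M_\ell\le\Gamma$.

**Lemma 4.4.** *Let $\eta=q/(10\Gamma)$. At all times, every edge of $G^+$ satisfies*
$$|f_e-\bar f_e|\le\eta\bar f_e\qquad\text{and}\qquad|1/f_e+1/f_e^2-w_e|\le3\eta w_e .$$
*Applying a step on $H_i$ decreases $\Phi$ by at least $\theta qM_i/(2\Gamma)$.*

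*Proof.* By Lemma 4.3(2), an edge $e$ of $H_0$ occurs at most $1+\lambda+\dots+\lambda^\ell\le\Lambda$ times in the walks of all nodes. Each such node has $w(\nu)\ge w_e$. Just before and just after a step, all nodes satisfy $w(\nu)|\mathrm{pend}(\nu)|\le2\theta$. At these moments,
$$|f_e-\bar f_e|\le2\Lambda\theta/w_e\le\eta\bar f_e .$$
Between steps, $f_e-\bar f_e$ changes only by being reset to zero. The second inequality follows because $\eta\le1/10$.

Both inequalities also hold along the segment between the old and the new flow. On this segment, $\partial\Phi/\partial f_e$ is within $3\eta w_e$ of $g_e$. The change $\Delta$ of the flow satisfies $g^\top\Delta\le-\theta qM_i/\Gamma$ and $\sum_ew_e|\Delta_e|\le\theta M_i$. So $\Phi$ drops by at least $\theta M_i(q/\Gamma-3\eta)$. ∎

**Lemma 4.5.** *Apart from repairs, one instance takes total time $(m/\epsilon)\cdot h^{O(1)}(\sigma\log m)^{O(\ell)}$.*

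*Proof.* We use that $y(v)\ge\delta(v)\ge1/n$. Lemma 4.9 proves this without reference to running times. In particular, the values $y(v)$ are decreased at most $nY$ times in total.

*Steps.* Initially $\Phi=O(mY)$. An insertion into $G$ raises $\Phi$ by $O(Y)$, and nothing else raises it. Since $c_e\ge1/n$, the term of $e$ in $\Phi$ is at least $f_e/(2n)+1/f_e-\ln(2n)$. Thus $f_e$ and $1/f_e$ stay polynomially bounded. So do the lengths and gradients at all levels, as required in Section 2. Moreover, $\Phi$ decreases by $\tilde O(mY)$ overall.

Let $X$ be the sum of $M_i$ over all applied steps, where $i$ is the level of the step. Lemma 4.4 gives
$$X=\tilde O\big(mY\Gamma/(\theta q)\big).$$
Finding and applying steps, which includes all failed builds, costs $K^{O(1)}X$.

*Flushes and refreshes.* Give the edges of $H_0$ height $1$, and give each other node height one more than its higher half. Heights are $O(\ell\log m)$. Let
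$$\Psi=\sum_\nu\mathrm{height}(\nu)\,w(\nu)\,|\mathrm{pend}(\nu)| .$$
A step on $H_i$ raises $\Psi$ by $\tilde O(\theta M_i)$. Flushing $\nu$ lowers it by at least $w(\nu)|\mathrm{pend}(\nu)|$. A refresh removes the term of its edge, including whatever is flushed onto that edge during the refresh.

So each iteration of item 1 of $\mathrm{Settle}$ lowers $\Psi$ by at least $\theta$, and there are $\tilde O(X)$ iterations. Flushes of destroyed pieces are charged to their construction. Hence the number of updates to $H_0$ and the number of calls to $\mathrm{Settle}$ are both at most some $U=\tilde O(X+mY)$. The final check of each call costs $K^{O(1)}$.

*Updates.* Let $\mathrm{ins}_i$ and $\mathrm{del}_i$ count all updates generated for $H_i$, excluding the edges created by builds. Lemma 4.3 gives
$$\mathrm{del}_{i+1}\le\lambda\,\mathrm{del}_i,\qquad\mathrm{ins}_{i+1}\le\lambda\,\mathrm{ins}_i+\Gamma\,\mathrm{del}_i .$$
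By induction, $\mathrm{del}_i\le\lambda^iU$ and $\mathrm{ins}_i\le(i+1)\Gamma\lambda^iU$. Each update takes amortized time at most $\Gamma$.

*Successful builds.* The first build of every level costs $O(\Gamma m)$ in total. Sparsifier $i$ expires at most $2\,\mathrm{ins}_{i+1}/M_{i+1}$ times. Each expiry is responsible for at most one successful build at each level $j\ge i$, at total cost $O(\Gamma M_i)$. This contributes $O(\Gamma\sqrt h\,\mathrm{ins}_{i+1})$.

The total is $mY(K\beta^\ell\lambda^\ell)^{O(1)}$, as claimed. ∎

### 4.3 Correctness

We first show that a sparsifier preserves cycles of large ratio.

**Lemma 4.6.** *Let $P$ be a surviving link with active ends. Then $H'$ contains a walk $Q$ with the same ends such that $w(Q)\le3\sigma\alpha\,w(P)$ and $|g(Q)-g(P)|\le4\sigma\alpha q\,w(P)$.*

*Proof.* Let $T$ cover $P$. We replace each edge $e=(u,v)$ of $P$ by a walk $Q_e$ of surviving forest edges and kept edges such that
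$$w(Q_e)\le3\sigma\,w_T(e),\qquad|g(Q_e)-g_e|\le4\sigma q\,w_T(e).$$
If $e$ is kept or lies in $T$, take $Q_e=e$. Otherwise $D_e$ survives. If $D_e$ is closed, it is not violating, and $Q_e=T[u,v]$ works.

In the remaining case, $D_e$ has a core edge $(a,b)$ at a scale $r<2w_T(e)$. Its spanner walk expands into at most $\sigma$ surviving detours whose non-forest edges are kept. Their total length is at most $\sigma r$, and their total gradient is within $2\sigma qr$ of $g(D_e)$. Prepend $T[u,a]$ and append $T[b,v]$ to obtain $Q_e$.

Concatenate the walks $Q_e$. The non-forest edges of the result are in $H'$. Each maximal subwalk in $T$ has active ends. The forest path between these ends uses only edges of that subwalk, so it survives. It has the same gradient and is no longer. By Lemma 2.4 it is a concatenation of edges of $H'$. Finally, use $w_T(P)\le\alpha w(P)$. ∎

**Lemma 4.7.** *At all times, $\rho(H)\le\beta(\rho(H')+Kq)$. Consequently, $\rho(H_0)\le1/2$ whenever $\mathrm{Settle}$ returns.*

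*Proof.* Every inserted or deleted edge has two active ends. So an edge with an inactive end is original and survives. Let $\mathrm{rad}(x)$ be the distance, in the original graph, from $x$ to the currently active vertices. If it is finite, it equals $w(\pi(x,p(x)))$. Every vertex outside $B(x)$ has original distance at least $\mathrm{rad}(x)$ from $x$.

Let $P$ be a simple path or simple cycle inside $B(x)$ that leads from $x$ to $u$. It has at most $K$ edges. By telescoping, $g(P)-g(\pi(x,u))$ is a signed sum of the values $g(C_{x,e})$ for $e\in P$. None of these walks is violating, and each has length at most $2w(P)$. Thus
$$|g(P)-g(\pi(x,u))|\le2Kq\,w(P).\tag{2}$$

Let $C$ be a simple cycle of $H$, and let $x_0$ be a vertex on it. If $C$ lies inside $B(x_0)$, then (2) gives $|g(C)|\le2Kq\,w(C)$, which suffices.

Otherwise go around $C$ once. Let $x_{j+1}$ be the first vertex after $x_j$ that is outside $B(x_j)$, stopping in any case on the return to $x_0$. Let $C_j$ be the part of $C$ from $x_j$ to $x_{j+1}$.

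If $x_{j+1}\notin B(x_j)$, then $\mathrm{rad}(x_j)\le w(C_j)$. This applies to $C_0$ and to all other parts except possibly the last. If the last part $C_j$ is an exception, it consists of original edges, so
$$\mathrm{rad}(x_j)\le w(C_j)+\mathrm{rad}(x_0)\le w(C_j)+w(C_0).$$
Summing over all parts gives $\sum_j\mathrm{rad}(x_j)\le2w(C)$.

We replace each $C_j$ by a walk from $p(x_j)$ to $p(x_{j+1})$. If $C_j$ contains a non-original edge, then it is that single edge, which is in $H'$ and joins the two pivots. Otherwise let $e=(u,x_{j+1})$ be its last edge and use
$$\pi(x_j,p(x_j))^{-1}\;\pi(x_j,u)\;e\;\pi(x_{j+1},p(x_{j+1})).$$
This is a link with active ends. It survives, because $e$ lies on $C$ and each of its other edges has an inactive end.

The replacements form a closed walk of length at most $w(C)+2\sum_j\mathrm{rad}(x_j)\le5w(C)$. The trips to the pivots cancel in the gradient. So by (2), its gradient is within $2Kq\,w(C)$ of $g(C)$. Lemma 4.6 turns it into a closed walk $C'$ of $H'$ with
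$$w(C')\le\beta\,w(C),\qquad|g(C')-g(C)|\le(2K+20\sigma\alpha)q\,w(C)\le\beta Kq\,w(C).$$
This proves the first claim.

When $\mathrm{Settle}$ returns, $\rho(H_\ell)\le q$. Hence $\rho(H_0)\le(\ell+1)K\beta^\ell q=1/2$. ∎

We now turn to distances. The next lemma is a primal form of the ball-growing argument in [CLMW26].

**Lemma 4.8.** *For every $v$, there is a directed $s$-$v$ path $P$ in $G^+$ with $w(P)\le2(R+R^2)$.*

*Proof.* Let $a(u)$ be the distance from $u$ to $v$ in $G^+$ under the lengths $1/f_e$. Define
$$Z(r)=1+\sum_{e=(u,u')}\min\big\{1,\;f_e\max\{0,r-a(u')\}\big\}.$$
This function is continuous and piecewise linear, with $Z(0)=1$ and $Z\le2m+1$.

For $0\le r<a(s)$, the set $\{u:a(u)\le r\}$ contains $v$ but not $s$. By (1), the flow entering it is at least $Z(r)$. Each entering edge $e=(u,u')$ satisfies $a(u')\le r<a(u')+1/f_e$, so it contributes $f_e$ to the right derivative of $Z$ at $r$. Hence $Z(r)\ge\exp(r)$, which gives $a(s)\le R$.

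On the corresponding path, $\sum1/f_e\le R$, and so $\sum1/f_e^2\le R^2$. By Lemma 4.4, $w_e\le2(1/f_e+1/f_e^2)$. ∎

**Lemma 4.9.** *We always have $y(v)\ge\delta(v)$. After the last call to $\mathrm{Settle}$ for an insertion, $y(v)\le\delta(v)+6A$.*

*Proof.* The lower bound holds initially, and insertions only decrease $\delta$. As long as $\delta\le y\le Y$, the distance from $s$ to $v$ in $G^+$ under the costs $c$ is exactly $\delta(v)$.

Consider a return of $\mathrm{Settle}$. Give each edge a forward arc of length $w_e/2+g_e$ and a backward arc of length $w_e/2-g_e$. By Lemma 4.7 there is no negative cycle. Let $\psi$ be the resulting distances from $s$. Since $c_e=g_e+w_e$, every edge $e=(u,v)$ satisfies
$$w_e/2\le c_e+\psi(u)-\psi(v)\le3w_e/2 .\tag{3}$$
Summing the left inequality along a cheapest path gives $\psi(v)\le\delta(v)$. Summing the right inequality along the path of Lemma 4.8 gives $\delta(v)\le\psi(v)+A$. Applying (3) to the helper edge now yields
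$$w_{e_v}/2-A\le y(v)-\delta(v)\le3w_{e_v}/2 .$$
If $w_{e_v}\ge4A$, decreasing $y(v)$ by $A$ therefore preserves $y(v)\ge\delta(v)$. Otherwise $y(v)\le\delta(v)+6A$. ∎

**Lemma 4.10.** *All repairs of one instance take time $\tilde O(mY)$. After each insertion, $\hat d_\tau(v)<\delta(v)+(12k+6)A$ for all $v$.*

*Proof.* Consider a repair on $V_j$ and a vertex $v\in V_{j+1}$. Beforehand,
$$Y\ge\hat d_\tau(v)\ge\delta(v)+12A(j+1).$$
So $\delta(v)$ is the cost of a cheapest $s$-$v$ path in $G$. Let $u$ be the last vertex on this path outside $V_j$. By Lemma 4.9, $\hat d_\tau(u)\le\delta(u)+6A+12Aj$. After the repair, $\hat d_\tau(v)\le\delta(v)+6A+12Aj$.

Thus every label in $V_{j+1}$ drops by at least $6A$, while the repair costs $\tilde O(\mathrm{vol}(V_{j+1}))$. Labels stay in $[0,Y]$ and never increase, which gives the time bound. The second claim follows from $V_k=\emptyset$ and Lemma 4.9. ∎

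**Proof of Theorem 1.** If $v\ne s$ and $\hat d_\tau(v)<Y$, then its stored edge $e=(u,v)$ satisfies $\hat d_\tau(v)\ge\hat d_\tau(u)+c_e$. Following stored edges therefore gives a simple $s$-$v$ path of weight at most $\mu\,\hat d_\tau(v)$, in constant time per edge. In particular, $\hat d(v)\ge d(s,v)$.

If $d(s,v)\in[\tau,2\tau)$, then $\delta(v)\le d(s,v)/\mu+1$ in instance $\tau$. Lemma 4.10 gives $\hat d_\tau(v)<d(s,v)/\mu+A'\le Y$. Hence
$$\hat d(v)<d(s,v)+\epsilon\tau\le(1+\epsilon)d(s,v).$$

There are $O(\log(nW))$ instances. By Lemmas 4.5 and 4.10, the total time is
$$\frac{m\log W}\epsilon\cdot h^{O(1)}(\sigma\log m)^{O(\log_hm)}.\tag{4}$$
Here $\log h=\Theta(\log^{2/3}m)$, while $\log\sigma$ and $\log_hm$ are both $O(\log^{1/3}m)$. The overhead in (4) is thus $2^{O(\log^{2/3}m)}$. The same estimate confirms that $q\ge1/m$ and $\Lambda\le m$. ∎

## 5 A Randomized Algorithm

We now set $h=\lceil2^{\sqrt{\log m\log\log m}}\rceil$ and $K=h^3$, and we construct a robust spanner of stretch $\tilde O(1)$. The rest of the algorithm is unchanged.

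### 5.1 Algorithm Description

Let $J$ and $N$ be as in Definition 4.1. Start with $S=\emptyset$, a working set $F=E(J)$, and a vertex potential $\psi=0$. The *residual* of an edge $e=(u,v)$ is $\tilde g_e=g_e-\psi(v)+\psi(u)$.

**Balancing Phase.** Let $\xi=\max_e|g_e|$. While $\xi>q$, do the following.

1. Apply Theorem 2.5(1) to $F$ with $\gamma=1/K$, and move the removed edges from $F$ to $S$. Let $\phi$ be the guaranteed conductance.
2. Repeat $I=\lceil100\phi^{-2}\ln m\rceil$ times. View $\tilde g$ as a flow on $F$. For each vertex $v$ incident to $F$, let $a(v)$ be its net inflow divided by $\deg_F(v)$. Simultaneously add $a(v)/2$ to each $\psi(v)$.
3. If at least $N$ edges of $F$ have $|\tilde g_e|>\xi/2$, correct the flow $\tilde g$ on a spanning forest of $F$ to get a circulation $z$. Return $-z/((I+2)\xi)$.
4. Otherwise move these edges from $F$ to $S$, and halve $\xi$.

**Sampling Phase.** Let $b=\lceil50N\ln m\rceil$. While $|F|>b$, do the following.

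1. Sample $b$ distinct edges of $F$ uniformly at random and add them to $S$.
2. Subdivide each sampled edge once. Apply Theorem 2.5(1) with $\gamma=1/20$ to the resulting simple graph. Its components after the removal are the *clusters* of this round. Vertices not touched by the sample are singleton clusters.
3. Assign each edge of $F$ with both ends in one cluster to that cluster, and remove it from $F$.

Finally, add what is left of $F$ to $S$.

**Deletions.** When an edge is deleted, remove it from $S$. Delete its two subdivision edges from every cluster that contains them, and run the pruning of Theorem 2.5(2). If a cluster exceeds the permitted number of deletions, prune all of it. Whenever a vertex of $J$ is pruned from a cluster, add all its remaining edges to $S$.

### 5.2 Runtime

Call a build *good* if all its expander decompositions succeed and each sampling round at least halves $F$.

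**Lemma 5.1.** *For every input, a build is good with probability at least $1-m^{-9}$. A good build meets the time and size bounds of Definition 4.1 for every deletion sequence.*

*Proof.* Consider a sampling round. Fix a partition of $V(J)$ that is crossed by more than half of $F$. By Hoeffding's inequality for sampling without replacement, the probability that at most $b/10$ sampled edges cross it is at most
$$\exp(-0.32\,b)\le m^{-16N}.$$
There are at most $m^N$ partitions. The decomposition removes at most $b/10$ edges, so at most $b/10$ sampled edges cross the partition into clusters. Hence the round halves $F$, except with probability $m^{-15}$ or when the decomposition fails.

Both phases then have $O(\log m)$ rounds, and a union bound gives the first claim.

Each round takes time $NK^{O(1)}$. A balancing round adds at most $2N$ edges to $S$, and a sampling round adds at most $b$. So $|S|=O(N\log^2m)\le Nh^{9/4}$.

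Clusters have conductance $1/\tilde O(1)$, and a deletion affects $O(\log m)$ of them. Amortized, it therefore prunes $\tilde O(1)$ vertices in $\tilde O(1)$ time. This includes clusters that are pruned entirely, since their size is $\tilde O(1)$ times their number of deletions. Each pruned vertex adds at most $K$ edges to $S$. ∎

### 5.3 Correctness

**Lemma 5.2.** *In a good build, the balancing phase either returns a step of gain $qN/K^{O(1)}$, or ends with $|\tilde g_e|\le q$ for all $e\in F$.*

*Proof.* By item 4, every round starts with $|\tilde g_e|\le\xi$ on $F$. The same holds when the loop ends, which gives the second alternative. It remains to consider a round that returns.

Let $D$ and $L$ be the degree matrix and the Laplacian of $F$. One repetition of item 2 replaces the vector $a$ by $a-\frac12D^{-1}La$, which is a step of lazy averaging. Thus $\|a\|_\infty\le\xi$ throughout, and each residual changes by at most $\xi$ per repetition. At the end, $|\tilde g_e|\le(I+1)\xi$.

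On each component, $a$ has degree-weighted mean zero. By Cheeger's inequality, each repetition multiplies $\|D^{1/2}a\|_2$ by at most $1-\phi^2/4$. After $I$ repetitions, the absolute net inflows sum to at most $\xi/m^2$.

The correction in item 3 therefore changes fewer than $N$ edges, each by at most $\xi/m^2$. In particular, $\|z\|_\infty\le(I+2)\xi$. Potential differences cancel on a circulation, so
$$g^\top z=\tilde g^\top z\ge\frac{N\xi^2}4-\frac{N(I+1)\xi^2}{m^2}\ge\frac{N\xi^2}8 .$$
The returned vector is thus a step of gain $N\xi/(8(I+2))$. This suffices because $\xi>q$ and $I=K^{O(1)}$. ∎

**Lemma 5.3.** *A good build satisfies Definition 4.1 with $\sigma=\tilde O(1)$, for every deletion sequence.*

*Proof.* By Lemmas 5.1 and 5.2, only the walks remain to be checked. A remaining edge $e\notin S$ was assigned to a cluster, and neither of its ends has been pruned there.

The unpruned part of this cluster has conductance $1/\tilde O(1)$, and hence diameter $\tilde O(1)$. A simple path in it between the ends of $e$ corresponds to a path $\pi$ of at most $\sigma=\tilde O(1)$ undeleted sampled edges. These edges lie in $S$.

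The edge $e$ and all edges of $\pi$ were in $F$ when the balancing phase ended. Since $e$ and $\pi$ have the same ends,
$$|g_e-g(\pi)|=|\tilde g_e-\tilde g(\pi)|\le(\sigma+1)q\le2\sigma q.\qquad∎$$

**Proof of Theorem 2.** As long as all spanner builds are good, the analysis of Section 4 applies with $\sigma=\tilde O(1)$. The overhead in (4) becomes
$$2^{O(\log h+\log m\log\log m/\log h)}=2^{O(\sqrt{\log m\log\log m})}.$$
Again $q\ge1/m$ and $\Lambda\le m$.

Since $1/\epsilon$ and $\log W$ are at most $m$, this time bound allows at most $m^4$ builds up to and including the first one that is not good. Each build uses fresh random bits. By Lemma 5.1, it is good with probability at least $1-m^{-9}$, conditioned on the entire past. A good build works for every later sequence of deletions, so adaptivity does not help the adversary. By a union bound, all builds are good with probability at least $1-m^{-5}$. ∎
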